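\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openproblem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Ergodicity of positive-rate probabilistic cellular automata\\ in terms of their invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
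\maketitle

\begin{abstract}
A probabilistic cellular automaton (PCA) with positive rates is known to be exponentially ergodic if it preserves a Bernoulli measure. Surjective cellular automata subject to additive noise are the basic example.

We prove that it is enough for one invariant measure to satisfy a logarithmic Sobolev inequality. This holds in every dimension, in discrete and in continuous time, with no reversibility or Gibbs assumption. The condition is also necessary for all one-dimensional PCA and all monotonic PCA with positive rates. We deduce that a positive-rate system preserving a finite-range Gibbs measure is always exponentially ergodic in one dimension, and is so in two dimensions exactly when the measure is weakly mixing. For systems preserving an Ising measure, we identify the region of exponential ergodicity in every dimension.

\medskip
\noindent\emph{Keywords:} probabilistic cellular automata, interacting particle systems, ergodicity, entropy method, coupling, logarithmic Sobolev inequality

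\smallskip
\noindent\emph{MSC2020:} 60K35; 60J05; 37B15; 82C20
\end{abstract}

\tableofcontents

\section{Introduction}

Place a symbol from a finite alphabet on each site of $\ZZ^d$, and redraw all the symbols at every time step, with probabilities that depend on the symbols nearby. The resulting Markov process is a \emph{probabilistic cellular automaton} (PCA). If the updates are instead triggered by Poisson clocks, one obtains an \emph{interacting particle system} (IPS). The system is \emph{ergodic} if its distribution tends to the same limit from all initial conditions. It has \emph{positive rates} if every update can produce every symbol, as happens when a deterministic cellular automaton (CA) is exposed to positive noise. The examples of Toom~\cite{Too80} and G\'acs~\cite{Gac01} show that positive rates do not guarantee ergodicity.

In many models, one invariant measure is known in advance. In computer science, a reversible CA subject to additive noise preserves the uniform Bernoulli measure. In statistical physics, the dynamics is often built so as to preserve a given Gibbs measure, with or without detailed balance (see e.g.~\cite{Kue84,CasMar15}). One would like to tell from this measure alone whether the system is ergodic.

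Marcovici, Sablik and Taati~\cite[Thm.~4.1]{MST19} proved that a surjective CA with positive additive noise drives every \emph{shift-invariant} measure to the uniform Bernoulli measure. Taati~\cite{Taa21} removed the shift invariance and obtained an exponential rate. The strongest result in this direction is due to Marcovici and Taati~\cite[Thms.~1 and~2]{MT26}: every positive-rate PCA or IPS with an invariant Bernoulli measure is exponentially ergodic. They ask whether a positive-rate system with an invariant Gibbs measure always converges to the set of Gibbs measures with the same specification~\cite[Question~1]{MT26}. The other partial answers that they list assume either shift invariance~\cite{Hol71,Kue84,DLR02} or reversibility~\cite{JK25}. For reversible Glauber dynamics, there is moreover a classical theory relating ergodicity to spatial mixing and to logarithmic Sobolev inequalities (LSI) in finite volumes~\cite{SZ92,MO94,MOS94,GZ03}.

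The argument of~\cite{MT26} splits off from the dynamics a site-by-site noise that itself preserves the invariant measure. This is possible only for product measures. We use erasures instead, and prove that a positive-rate system is exponentially ergodic as soon as one of its invariant measures satisfies the LSI. We then prove the converse for one-dimensional PCA and for monotonic PCA. In these two classes the hypothesis therefore cannot be weakened, and exponential ergodicity is a property of the invariant measure alone. For finite-range interactions, we obtain a positive answer to the question of~\cite{MT26} in one dimension, in two dimensions under weak mixing, and for the Ising model in every dimension off the transition line. We do not treat convergence in the presence of phase coexistence.

Section~\ref{sec:prelim} fixes the setting and tabulates the results. The proofs are grouped by technique: entropy (Sec.~\ref{sec:entropy}), coupling (Sec.~\ref{sec:coupling}) and spatial mixing (Sec.~\ref{sec:mixing}). Section~\ref{sec:open} lists some remaining questions.

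\section{Preliminaries and results}
\label{sec:prelim}

\subsection{Notation and terminology}

Let $S$ be a finite alphabet with $\abs{S}\geq2$. Distances in $\ZZ^d$ are taken in the sup norm, and $\Lambda_n=[-n,n]^d\cap\ZZ^d$. The neighbourhood is $\Nb=\Lambda_r$ for some $r\geq1$. We put $m=\abs{\Nb}$ and $\Nb(A)=A+\Nb$. For a finite set $A$, we write $[w]$ for the cylinder of a pattern $w\in S^A$, $\mu_A$ for the marginal of a measure $\mu$, and $\norm{\mu-\nu}_A$ for the total variation distance between $\mu_A$ and $\nu_A$. The letters $C$ and $c$ stand for positive constants that may change from line to line.

A PCA is given by a stochastic matrix $\varphi:S^\Nb\times S\to[0,1]$. From a configuration $x$, the new symbols are drawn independently, with law $\varphi(x_{\Nb(k)},\cdot)$ at site $k$. The PCA has \emph{positive rates} if $\varphi\geq\varepsilon$ for some $\varepsilon>0$. It is \emph{monotonic} if $S$ is totally ordered and $\varphi(w,\cdot)$ is stochastically non-decreasing in $w$.

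An IPS is given by a stochastic matrix $K$ on $S^\Nb$. Each site $j$ carries a Poisson clock of rate~$1$. When it rings, the pattern on $\Nb(j)$ is redrawn according to $K$. We denote the kernel of this update by $K_j$, so that the generator is $\mathcal{L}g=\sum_j(K_jg-g)$. The IPS has \emph{positive rates} if $K(w,w')\geq\varepsilon>0$ whenever $w$ and $w'$ agree off the origin. This includes the single-site updates of~\cite{MT26} and allows additional moves involving several sites.

By a \emph{system} we mean a PCA or an IPS, with transition kernels $\Phi^t$. Given an invariant measure $\pi$, let
\[
 d_A(t)=\sup_x\norm{\Phi^t(x,\cdot)-\pi}_A .
\]
The system is \emph{uniformly ergodic} if $d_A(t)\to0$ for each finite $A$. It is \emph{exponentially ergodic} if $d_A(t)\leq C\abs{A}e^{-ct}$ for all finite $A$ and all $t$.

A measure $\pi$ has \emph{finite energy} with constant $\varepsilon$ if $\pi([w]\cap\{x_k=a\})\geq\varepsilon\pi([w])$ for all $a\in S$, $w\in S^A$ and $k\notin A$. An invariant measure of a positive-rate PCA has finite energy, because each $\Phi(x,\cdot)$ does. So does every \emph{Gibbs measure}, a term that we reserve for finite-valued, finite-range, shift-invariant interactions.

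Every invariant measure of a positive-rate system satisfies
\begin{equation}\label{eq:support}
 \pi([w])\geq e^{-c_0\abs{A}}\qquad(w\in S^A),
\end{equation}
with $c_0=m+\log(1/\varepsilon)$. For a PCA this follows from finite energy. For an IPS, consider the event that during one unit of time each clock in $A$ rings exactly once, no other clock in $\Nb(A)$ rings, and the ring at each $j\in A$ writes $w_j$ at $j$ and changes nothing else.

\subsection{The logarithmic Sobolev inequality}

Let $x^{k,a}$ be the configuration $x$ with the symbol at $k$ replaced by $a$. For local functions $f\geq0$ and $u$, set
\[
 \Ent f=\pi(f\log f)-\pi(f)\log\pi(f),\qquad
 \Dir_k(u)=\sum_{a\in S}\int\big(u(x^{k,a})-u(x)\big)^2\pi(\mathrm{d}x),
\]
and $\Dir=\sum_k\Dir_k$. Let $\gamma(A)$ be the least constant such that
\[
 \Ent(u^2)\leq\gamma(A)\,\Dir(u)
\]
for all $u\geq0$ depending only on the sites in $A$. It is non-decreasing in $A$. We put $\gamma_n=\gamma(\Lambda_n)$ and say that $\pi$ \emph{satisfies the LSI} if $\sup_n\gamma_n<\infty$. This is a property of $\pi$ alone: it involves neither the dynamics nor any boundary conditions.

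We use the following standard facts (see e.g.~\cite{GZ03}). We have $\Ent(u^2)\geq\Var u$ for $u\geq0$. The entropy of a function under a product of two measures is at most the sum of its expected entropies in each factor. Finally, let $Y$ be a bounded function of countably many independent, finite-valued variables, with finitely many different laws. If $\Var_v$ denotes the variance with respect to the variable $v$ alone, then
\begin{equation}\label{eq:product}
 \Var Y\leq\sum_v\EE\Var_vY,\qquad \Ent(Y^2)\leq C\sum_v\EE\Var_vY,
\end{equation}
where $C$ depends only on these laws. In particular, Bernoulli measures satisfy the LSI.

Let $\osc_Bu(x)$ be the oscillation of $u$ over the configurations that agree with $x$ outside $B$.

\begin{lemma}\label{lem:osc}
If $\pi$ has finite energy with constant $\varepsilon$, then for every finite $B$ and every local $u$,
\[
 \pi\big((\osc_Bu)^2\big)\leq\abs{B}\,\varepsilon^{-\abs{B}}\sum_{k\in B}\Dir_k(u).
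\]
\end{lemma}
\begin{proof}
Fix the finitely many symbols outside $B$ on which $u$ depends. Any two patterns on $B$ are joined by at most $\abs{B}$ distinct single-site changes. Hence $(\osc_Bu)^2\leq\abs{B}\sum_{w\in S^B}\sum_{k\in B}\sum_a(u(w^{k,a})-u(w))^2$. Each $w$ has conditional probability at least $\varepsilon^{\abs{B}}$, and the claim follows.
\end{proof}

\subsection{Summary of results}

In the table below, the system has positive rates and $\pi$ is one of its invariant measures. We abbreviate exponential and uniform ergodicity to EE and UE.

\begin{center}
\begin{tabular}{|c||l|l|l|}
\hline
 & \textbf{Setting} & \textbf{Result} & \textbf{Reference}\\
\hline\hline
I & Any system & LSI $\Rightarrow$ EE & Thm.~\ref{thm:main}(a)\\
II & Any system & $\gamma_n=o(n)$ $\Rightarrow$ UE & Thm.~\ref{thm:main}(b)\\
\hline
III & Monotonic PCA & LSI $\Leftrightarrow$ EE & Thm.~\ref{thm:monotonic}\\
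IV & Any PCA, $d=1$ & LSI $\Leftrightarrow$ EE & Thm.~\ref{thm:1d}\\
\hline
V & $\pi$ has finite energy, $d=1$ & $\psi$-mixing $\Rightarrow$ UE & Thm.~\ref{thm:psi}\\
VI & $\pi$ is Gibbs, $d=1$ & EE always holds & Thm.~\ref{thm:psi}\\
VII & $\pi$ is Gibbs, $d=2$ & weak mixing $\Leftrightarrow$ LSI $\Leftrightarrow$ EE & Thm.~\ref{thm:2d}\\
VIII & $\pi$ is Ising, $d\geq2$ & ($h\neq0$ or $\beta<\beta_c$) $\Leftrightarrow$ EE & Thm.~\ref{thm:ising}\\
\hline
\end{tabular}
\end{center}

Case~I contains the ergodicity theorems of~\cite{MT26}, and hence those of~\cite{Taa21} and~\cite[Sec.~4]{MST19}. Cases~III and~IV show that its hypothesis is sharp. The remaining cases translate it into conditions on spatial mixing.

\section{Entropy method: from the LSI to ergodicity}
\label{sec:entropy}

Our aim in this section is the following theorem.

\begin{theorem}\label{thm:main}
Let $\pi$ be an invariant measure of a positive-rate PCA or IPS on $\ZZ^d$.
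\begin{enumerate}
\item[\rm(a)] If $\pi$ satisfies the LSI, then $d_A(t)\leq C\abs{A}^{1/2}e^{-ct}$ for all finite $A$ and all $t$.
\item[\rm(b)] If $\gamma_n=o(n)$, then for each finite $A$, the distance $d_A(t)$ tends to $0$ faster than any power of~$1/t$.
\end{enumerate}
In both cases, $\pi$ is the only invariant measure.
\end{theorem}

As in~\cite{MT26}, we follow the relative entropy
\[
 D_A(\mu)=\sum_{w\in S^A}\mu([w])\log\frac{\mu([w])}{\pi([w])}=\Ent f_A,\qquad\text{where } f_A=\frac{\mu_A}{\pi_A},
\]
along the dependence cone of $A$. By~\eqref{eq:support} and Pinsker's inequality,
\begin{equation}\label{eq:pinsker}
 2\norm{\mu-\pi}_A^2\leq D_A(\mu)\leq c_0\abs{A}.
\end{equation}
The idea is that a positive-rate PCA ignores a random set of its input sites. Under the LSI, such a set carries a fixed fraction of the relative entropy.

\subsection{The effect of erasures on entropy}

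The next lemma is a variant, for independent erasures, of a theorem of Lee~\cite{Lee23} on resampling several coordinates at once.

\begin{lemma}\label{lem:erasure}
Let $\pi$ have finite energy with constant $\varepsilon$. Let $A$ be finite and non-empty, and let $A_p$ contain each site of $A$ independently with probability $p\in(0,1]$. Then for every $\mu$,
\[
 \EE D_{A_p}(\mu)\leq p^{\varepsilon/(2\gamma(A))}D_A(\mu).
\]
\end{lemma}
\begin{proof}
We omit $\mu$ from the notation. For $k\in B\subseteq A$, the chain rule gives
\[
 D_B-D_{B\setminus k}=\pi\big(\Ent(f_B\mid x_{B\setminus k})\big)\geq\pi\big(\Var(\sqrt{f_B}\mid x_{B\setminus k})\big)\geq\frac{\varepsilon}{2}\,\Dir_k(\sqrt{f_B}).
\]
The last step uses finite energy and the formula $\Var_qu=\frac12\sum_{a,b}q(a)q(b)(u(a)-u(b))^2$. Summing over $k$, we get $\sum_{k\in B}(D_B-D_{B\setminus k})\geq\frac{\varepsilon}{2\gamma(A)}D_B$. The polynomial $g(p)=\EE D_{A_p}$ therefore satisfies
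\[
 pg'(p)=\EE\sum_{k\in A_p}\big(D_{A_p}-D_{A_p\setminus k}\big)\geq\frac{\varepsilon}{2\gamma(A)}\,g(p).
\]
Thus $g(p)p^{-\varepsilon/(2\gamma(A))}$ is non-decreasing, and its value at $p=1$ is $D_A$.
\end{proof}

\subsection{Discrete time}

\begin{proposition}\label{prop:pca}
Let $\Phi$ be a PCA with $\varphi\geq\varepsilon>0$ and invariant measure $\pi$, and put $\kappa=\frac{\varepsilon}{2}(\varepsilon/m)^m$. For every $\mu$ and every finite non-empty $A$,
\[
 D_A(\mu\Phi)\leq e^{-\kappa/\gamma(\Nb(A))}\,D_{\Nb(A)}(\mu).
\]
\end{proposition}
\begin{proof}
Let $\xi_{i,n}$, for $i\in\ZZ^d$ and $n\in\Nb$, be independent Bernoulli variables with parameter $\theta=\varepsilon/m$. Call site $i$ \emph{blank} if $\xi_{i,n}=1$ for some $n$. Sites are blank independently, with probability $\alpha=1-(1-\theta)^m\leq\varepsilon$. We can write $\varphi=\alpha/\abs{S}+(1-\alpha)\varphi'$ for a local rule $\varphi'$. One step of $\Phi$ is thus obtained by drawing a uniform symbol at each blank site and applying $\varphi'$ elsewhere. Let $\Phi_\xi$ denote this kernel for given $\xi$, so that $\Phi=\EE\Phi_\xi$.

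Let $E$ be the set of sites $k$ such that $\xi_{k-n,n}=1$ for all $n\in\Nb$. Different sites $k$ involve disjoint sets of variables, so $E$ contains each site independently with probability $\theta^m$. If $k\in E$, then every site that has $k$ as a neighbour is blank. Hence $\Phi_\xi(x,\cdot)_A$ depends only on $x_{\Nb(A)\setminus E}$.

Since $\pi=\pi\Phi$, the joint convexity of relative entropy and the data processing inequality give
\[
 D_A(\mu\Phi)\leq\EE\,D\big((\mu\Phi_\xi)_A\,\big\|\,(\pi\Phi_\xi)_A\big)\leq\EE\,D_{\Nb(A)\setminus E}(\mu).
\]
It remains to apply Lemma~\ref{lem:erasure} with $p=1-\theta^m\leq e^{-\theta^m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for PCA]
Iterating Proposition~\ref{prop:pca} and using~\eqref{eq:pinsker}, we find
\[
 2d_A(t)^2\leq c_0\abs{A}(2rt+1)^d\exp\Big(-\sum_{s=1}^t\frac{\kappa}{\gamma(A+\Lambda_{rs})}\Big).
\]
In case~(a), the sum is at least $ct$, uniformly in $A$. In case~(b), its ratio to $\log t$ tends to infinity.
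\end{proof}

\subsection{Continuous time}

\begin{proposition}\label{prop:ips}
Let $\pi$ be invariant for a positive-rate IPS, and let $\mu_t=\mu\Phi^t$. For every $t>0$ and every finite non-empty $A$,
\[
 \frac{\mathrm{d}}{\mathrm{d}t}D_A(\mu_t)\leq-\frac{\varepsilon}{2\gamma(A)}D_A(\mu_t)+2\sum_{j\in\Nb(A)}\big(D_{A\cup\Nb(j)}(\mu_t)-D_A(\mu_t)\big).
\]
\end{proposition}
\begin{proof}
Let $f$ and $F_j$ be the densities of the marginals of $\mu_t$ on $A$ and on $A\cup\Nb(j)$ with respect to those of $\pi$. They are positive, by the argument for~\eqref{eq:support}. The derivative equals $\mu_t(\mathcal{L}\log f)$. Subtracting $\pi(\mathcal{L}f)=0$, we can write it as
\[
 \sum_{j\in\Nb(A)}\iint\Big(F_j(x)\log\frac{f(y)}{f(x)}-f(y)+f(x)\Big)K_j(x,\mathrm{d}y)\,\pi(\mathrm{d}x).
\]
Let $\chi(a,b)=a\log(a/b)-a+b$. The integrand is $\chi(F_j(x),f(x))-\chi(F_j(x),f(y))$. Since $\chi(a,b)\geq(\sqrt a-\sqrt b)^2$, we have
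\[
 \big(\sqrt{f(x)}-\sqrt{f(y)}\big)^2\leq2\chi(F_j(x),f(x))+2\chi(F_j(x),f(y)).
\]
The integrand is therefore at most $2\chi(F_j(x),f(x))-\frac12(\sqrt{f(x)}-\sqrt{f(y)})^2$. The first term integrates to $2(D_{A\cup\Nb(j)}-D_A)$. By positive rates, the second terms contribute at most $-\frac{\varepsilon}{2}\Dir(\sqrt f)\leq-\frac{\varepsilon}{2\gamma(A)}D_A$ in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for IPS]
Attach a clock of rate $2$ to each site. Define a growing set $A_s$ by $A_0=A$ and the following rule: when the clock at $j$ rings and $\Nb(j)$ meets the current set, add $\Nb(j)$ to it. The last term in Proposition~\ref{prop:ips} is the generator of this process applied to $B\mapsto D_B(\mu_t)$.

The set $A_s$ is the union of the sets grown from the individual sites of $A$. If the set grown from $k$ has reached distance $2rn$ by time $s$, then there have been $n$ successive rings along a path from $k$ with steps of length at most $2r$. This has probability at most $(2\abs{\Lambda_{2r}}s)^n/n!$, which is at most $e^{-n}$ when $n\geq2e^2\abs{\Lambda_{2r}}s$. Consequently,
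\begin{equation}\label{eq:growth}
 \EE\abs{A_t}^2\leq C\abs{A}^2(1+t)^{2d}.
\end{equation}
Moreover, for fixed $A$ there is a constant $v$ such that, with probability $1-O(e^{-\sqrt t})$, we have $A_s\subseteq\Lambda_{vs}$ for all $s\geq\sqrt t$.

Put $I_s=\int_0^s\frac{\varepsilon}{2\gamma(A_{s'})}\,\mathrm{d}s'$. By Proposition~\ref{prop:ips}, the process $e^{-I_s}D_{A_s}(\mu_{t-s})$, $0\leq s\leq t$, is a local submartingale. It is dominated by the integrable variable $c_0\abs{A_t}$, so it is a submartingale. Hence
\[
 2d_A(t)^2\leq\sup_\mu D_A(\mu_t)\leq c_0\,\EE\big[\abs{A_t}e^{-I_t}\big].
\]
In case~(a) we have $I_t\geq ct$, and~\eqref{eq:growth} gives the claim. In case~(b), fix $M>0$. For large $t$ we have $I_t\geq M\log t$ outside an event of probability $O(e^{-\sqrt t})$. The claim follows from~\eqref{eq:growth} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{remark}
By part~(a), the mixing time of a region is at most logarithmic in its cardinality, however spread out the region is. By part~(b), every invariant measure of a non-ergodic positive-rate system has $\limsup_n\gamma_n/n>0$.
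\end{remark}

\section{Coupling method: from ergodicity to the LSI}
\label{sec:coupling}

We now turn to the converse of Theorem~\ref{thm:main}(a). The invariant measure is not assumed to be Gibbs, so the usual criteria for the LSI are not available. Instead, we represent it as a function of independent variables by coupling from the past, as in~\cite{BS99} and~\cite[Sec.~3]{MST19}. The main point is that the distant past is unlikely to matter \emph{even after conditioning on the present configuration}. The reason is that recent noise can produce any pattern at a bounded cost per site.

\subsection{Coalescing update maps}

An \emph{update map} of range $\rho$ is a random map $G(x)_k=g\big((x_{k+i},\omega_{k+i})_{i\in\Lambda_\rho}\big)$, where the $\omega_k$ are i.i.d.\ and finite-valued. It \emph{realizes} a kernel $\Psi$ if $G(x)$ has law $\Psi(x,\cdot)$ for each $x$. Site $k$ is \emph{open} if $x\mapsto G(x)_k$ is not constant. We denote the probability of this event by $q(G)$. One step of a PCA is realized by the map $x\mapsto(U_k(x_{\Nb(k)}))_k$, for suitable i.i.d.\ random functions $U_k:S^\Nb\to S$. We call this a \emph{standard} update.

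\begin{proposition}\label{prop:coalescence}
Let $\Phi$ be a positive-rate PCA with invariant measure $\pi$. Suppose that some power $\Phi^T$ is realized by an update map $G$ of range $\rho_0$ with $q(G)\leq1/(4\abs{\Lambda_r}\abs{\Lambda_{\rho_0+r}})$. Then $\pi$ satisfies the LSI.
\end{proposition}
\begin{proof}
\emph{Step 1: simulation from the past.}
Choose a standard update in which, for each $a\in S$, the function $U_k$ is the constant $a$ with probability at least $\varepsilon$. Let $H$ be $G$ followed by this update. Then $H$ realizes $\Phi^{T+1}$ and has range $\rho=\rho_0+r$. With $M=\abs{\Lambda_\rho}$, we have $q(H)\leq1/(4M)$.

Take independent copies $H^0,H^1,\ldots$ of $H$. The variables $\omega^i_k$ and $U^i_k$ of $H^i$ form \emph{layer} $i$. An \emph{open path} is a sequence $k_0,\ldots,k_i$ with steps of length at most $\rho$ in which $k_l$ is open for $H^l$ for each $l<i$. Tracing a disagreement backwards shows the following.
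\begin{itemize}
\item[$(*)$] If the images of $x$ and $x'$ under $H^0\circ\cdots\circ H^{i-1}$ differ at $k_0$, then there is an open path $k_0,\ldots,k_i$ with $x_{k_i}\neq x'_{k_i}$.
\end{itemize}
The expected number of such paths from a given $k_0$ is at most $4^{-i}$. Hence $X^i=\lim_nH^i\circ\cdots\circ H^n(x)$ exists almost surely and does not depend on $x$. It has law $\pi$, and $X^i=H^i(X^{i+1})$.

\emph{Step 2: the relevant sites.}
Fix a variable $v$ at site $k$ in layer $n\geq1$. Put $W_i=k+\Lambda_{3\rho(n-i+1)}$ for $0\leq i\leq n$, and define
\[
 R_0=W_0,\qquad R_{i+1}=W_{i+1}\cap\big(\{j\in R_i: j\text{ is open for }H^i\}+\Lambda_\rho\big).
\]
The set $R_i$ depends only on layers $0,\ldots,i-1$. An open path with $k_i\in W_i$ has $k_l\in W_l$ for all $l\leq i$, and hence $k_i\in R_i$. By $(*)$, modifying $X^i$ inside $W_i\setminus R_i$ has no effect on $X^0$. In particular, $X^0$ does not depend on $v$ when $R_n=\varnothing$.

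Let $Z_i=\abs{R_{i+1}}+\cdots+\abs{R_n}$ and $\lambda=1/(2M^2)$. The size of $R_{l+1}$ is at most $M$ times the number of open sites in $R_l$. Within each of the $M$ residue classes modulo $2\rho+1$, sites are open independently. H\"older's inequality over these classes gives
\[
 \EE\big[e^{2\lambda\abs{R_{l+1}}}\mid R_0,\ldots,R_l\big]\leq\big(1+(e-1)q(H)\big)^{\abs{R_l}/M}\leq e^{\lambda\abs{R_l}}.
\]
By backward induction on $i$, it follows that
\begin{equation}\label{eq:moment}
 \EE\big[e^{\lambda Z_i}\mid R_0,\ldots,R_i\big]\leq e^{\lambda\abs{R_i}}.
\end{equation}

\emph{Step 3: conditioning on the present.}
Let $Q$ be the set of variables in layers $0,\ldots,n$ at sites of $W_0$, and let $\mathfrak{G}$ be the $\sigma$-algebra generated by all other variables. For $i<n$, let $V_i\subseteq Q$ consist of
\begin{itemize}
\item the variables $U^i_j$ with $j\in W_i$, and
\item for each $i\leq l<n$, the variables of layer $l$ at sites of $W_{l+1}+\Lambda_{2\rho}$.
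\end{itemize}
Let $\mathfrak{F}_i\supseteq\mathfrak{G}$ be generated by the variables outside $V_i$. The set $R_i$ is $\mathfrak{F}_i$-measurable, and $Z_i$ is a function of $R_i$ and the variables in $V_i$. So~\eqref{eq:moment} also holds conditionally on $\mathfrak{F}_i$.

A variable of layer $l$ affects $X^i$ only within distance $\rho(l-i+1)$. Since
\[
 3\rho(n-l)+2\rho+\rho(l-i+1)\leq3\rho(n-i+1),
\]
the variables in $V_i$ affect $X^i$ only inside $W_i$. Given $\mathfrak{F}_i$, the configuration $X^0$ is thus a function of $X^i_{R_i}$, by Step~2. The variables $U^i_j$ with $j\in R_i$ force any prescribed pattern on $R_i$ with probability at least $\varepsilon^{\abs{R_i}}$. Hence, given $\mathfrak{F}_i$, each possible value of $X^0$ has probability at least $\varepsilon^{\abs{R_i}}$. We deduce that
\[
 \EE\big[e^{\lambda Z_i}\mid\mathfrak{F}_i,X^0\big]\leq\varepsilon^{-\abs{R_i}}e^{\lambda\abs{R_i}}.
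\]
By Jensen's inequality, $\EE[Z_i\mid\mathfrak{F}_i,X^0]\leq\Gamma\abs{R_i}$, where $\Gamma=1+\lambda^{-1}\log(1/\varepsilon)$.

Set $z_i=\EE[Z_i\mid\mathfrak{G},X^0]$. We obtain $z_0\leq\Gamma\abs{W_0}$, and $z_i\leq\Gamma(z_{i-1}-z_i)$ for $1\leq i<n$. Therefore
\begin{equation}\label{eq:posterior}
 \PP(R_n\neq\varnothing\mid\mathfrak{G},X^0)\leq z_{n-1}\leq\delta_n,\qquad\text{where }\delta_n=\Gamma\abs{\Lambda_{3\rho(n+1)}}\Big(\frac{\Gamma}{\Gamma+1}\Big)^{n-1}.
\end{equation}

\emph{Step 4: the inequality.}
Let $u\geq0$ be local, and put $Y=u(X^0)$ and $a_v=\EE\Var_vY$. Neither the event $\{R_n\neq\varnothing\}$ nor $\bar Y=\EE[Y\mid\mathfrak{G}]$ depends on $v$, and $\Var_vY$ vanishes off this event. Since $Y-\bar Y$ is determined by $\mathfrak{G}$ and $X^0$, we get from~\eqref{eq:posterior} and~\eqref{eq:product} that
\[
 a_v\leq\EE\big[\mathbf{1}_{\{R_n\neq\varnothing\}}(Y-\bar Y)^2\big]\leq\delta_n\,\EE(Y-\bar Y)^2\leq\delta_n\sum_{v'\in Q}a_{v'}.
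\]
Let $b_n$ be the sum of $a_v$ over layer $n$; it has finitely many non-zero terms. Summing over $v$ gives
\[
 b_n\leq\eta_n(b_0+\cdots+b_n),\qquad\text{where }\eta_n=2\abs{\Lambda_{3\rho(n+1)}}\delta_n.
\]
Choose $n_0$, independent of $u$, such that $\sum_{n>n_0}\eta_n\leq\frac12$. Then every partial sum of $\sum_nb_n$ is at most $2(b_0+\cdots+b_{n_0})$. For $v$ at site $k$ in a layer $n\leq n_0$, we have $a_v\leq\pi((\osc_Bu)^2)$ with $B=k+\Lambda_{\rho(n_0+1)}$. By~\eqref{eq:product} and Lemma~\ref{lem:osc}, we conclude that $\Ent(u^2)\leq C\sum_nb_n\leq C\Dir(u)$.
\end{proof}

\subsection{Monotonic PCA}

\begin{theorem}\label{thm:monotonic}
For a monotonic positive-rate PCA on $\ZZ^d$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] the PCA is exponentially ergodic;
\item[\rm(ii)] it has an invariant measure satisfying the LSI;
\item[\rm(iii)] it has an invariant measure with $\gamma_n=o(n)$.
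\end{enumerate}
\end{theorem}
\begin{proof}
Condition (ii) implies (iii) trivially, and (i) by Theorem~\ref{thm:main}(a). Each of (i) and (iii) implies $d_{\{0\}}(t)=o(t^{-d})$, the latter by Theorem~\ref{thm:main}(b). Identify $S$ with $\{1,\ldots,\abs{S}\}$ and use the standard update defined by quantiles, which preserves the order. The composition $G$ of $T$ such updates has range $rT$. The origin is open exactly when the images of the maximal and the minimal configurations differ there. The expected difference of the two symbols is at most $2\abs{S}d_{\{0\}}(T)$. Thus $q(G)=o(T^{-d})$, and Proposition~\ref{prop:coalescence} gives (ii).
\end{proof}

\subsection{One-dimensional PCA}

\begin{theorem}\label{thm:1d}
A positive-rate PCA on $\ZZ$ is exponentially ergodic if and only if it has an invariant measure satisfying the LSI.
\end{theorem}

B\'erard~\cite{Ber21} proved that every exponentially ergodic positive-rate PCA on $\ZZ$ admits a locally defined coupling from the past. Steps~1--3 below give a version of his result in the form that Proposition~\ref{prop:coalescence} requires.

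\begin{proof}
The ``if'' part is Theorem~\ref{thm:main}(a). Assume exponential ergodicity. Let $n$ be large, and put $\ell(n)=2\lceil(\log n)^2\rceil$.

\emph{Step 1: a common component.}
We claim that for each interval $I$ with $\abs{I}\leq n$, there is a distribution $\nu_I$ such that
\begin{equation}\label{eq:minor}
 \Phi^{\ell(n)}(x,\cdot)_I\geq(1-1/n)\,\nu_I\qquad\text{for all }x.
\end{equation}
Let $t=\ell(n)/2$ and $I'=I+\Lambda_{rt}$. At most $2n$ sites of $x$ are relevant, and $d_I(t)\leq d_{I'}(t)\leq\delta$, where $\delta=2Cne^{-ct}$. We can write $\Phi^t(x,\cdot)_{I'}=(1-\delta)\alpha_x+\delta\alpha'_x$, where $\alpha_x$ and $\alpha'_x$ are distributions and $\alpha_x\leq2\pi_{I'}$.

Use a single coin, for all $x$, to choose between the two terms. Sample all the $\alpha_x$ by rejection from a single i.i.d.\ sequence with law $\pi_{I'}$; for each $x$, a trial is accepted with probability $\frac12$. With probability at least $1-\delta-\abs{S}^{2n}2^{-n^2}$, this produces at most $n^2$ distinct patterns on $I'$. Given these patterns, couple the result on $I$ of $t$ further steps from each of them with one sample from $\pi_I$, each with failure probability at most $\delta$. All the results then coincide with probability at least $1-1/n$, which proves~\eqref{eq:minor}.

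\emph{Step 2: overwriting an interval.}
Put $s=\ell(n)$ and $s'=\ell(2rs)$. Run $s$ standard updates from $x$, obtaining $Y^1,\ldots,Y^s$. The \emph{funnel} of an interval $J$ is the set of update variables at sites $k$ and times $j\leq s$ with $k+\Lambda_{r(s-j)}\subseteq J$. These variables have no effect on $Y^s$ outside $J$. We claim that if $4rs<\abs{J}\leq n$, then given the variables outside the funnel, the law of $Y^s_J$ is at least $p\nu'_J$. Here the distribution $\nu'_J$ depends neither on $x$ nor on the conditioning, and
\[
 p=\tfrac18\varepsilon^{8rs'}=n^{-o(1)}.
\]

Split $J$ into two end intervals $J_1,J_2$ of length $2rs$ and a middle interval $I_0$. All the variables on which $Y^s_{I_0}$ depends lie in the funnel of $J$, so its conditional law is at least $\frac12\nu_{I_0}$ by~\eqref{eq:minor}. For $i=1,2$, let $I_i$ be $J_i$ with $2rs'$ sites removed at each end. The variables of the last $s'$ steps on which $Y^s_{I_i}$ depends lie in the funnel of $J_i$. The other variables determine $Y^{s-s'}$, as well as $Y^s$ outside $J_i$. Given them, the law of $Y^s_{I_i}$ is at least $\frac12\nu_{I_i}$, by~\eqref{eq:minor} with $2rs$ in place of $n$. Finally, given all this, the remaining $8rs'$ sites of $J$ show a fixed pattern with probability at least $\varepsilon^{8rs'}$. The claim follows.

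\emph{Step 3: the update map.}
Partition $\ZZ$ into blocks of length $n$. The \emph{core} of a block is obtained by removing $2rs$ sites at each end. We compose independent stages $0,1,\ldots,N$, where $N=\lceil\sqrt n\rceil$. Each stage realizes $\Phi^s$ and treats all blocks alike.

In stage $0$, each block tosses a coin with success probability $1-1/n$. On success, the output on its core $I$ is drawn from $\nu_I$, regardless of the input. Otherwise it is drawn from the normalized remainder in~\eqref{eq:minor}. The update variables on which the core depends are then drawn from their conditional law, given this output and the input on the block. All other variables are drawn as usual.

In stage $i\geq1$, consider the intervals $J$ of length $2(i+2)rs$ centred at the block boundaries. Draw the variables outside their funnels as usual; this determines the output outside these intervals. Given these variables, the outputs on the different intervals are independent. For each $J$, toss a coin with success probability $p$. On success, draw the output on $J$ from $\nu'_J$. Otherwise draw it from the normalized remainder, which involves only the input and the variables within distance $rs$ of $J$.

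All the random choices range over finite sets of local functions, and $Nrs=o(n)$. When blocks are viewed as single sites, the composition $G$ of the stages is therefore an update map of range~$1$.

Suppose that stage $0$ succeeds in a block $B$ and in its two neighbours. By induction on $i$, the sites of these three blocks that still depend on the input after stage $i$ lie within the intervals of length $2(i+2)rs$ around the boundaries. Once a coin succeeds at one of the two boundaries of $B$, no such site remains near that boundary, and none appears there later. Hence
\[
 q(G)\leq3/n+2(1-p)^N\longrightarrow0\qquad\text{as }n\to\infty.
\]

\emph{Step 4: conclusion.}
On the alphabet $S^n$ of blocks, $\Phi$ is a positive-rate PCA with neighbourhood $\Lambda_1$. For large $n$, Proposition~\ref{prop:coalescence} gives $\Ent(u^2)\leq C\sum_B\pi((\osc_Bu)^2)$, where the sum runs over the blocks. Lemma~\ref{lem:osc} turns this into the LSI for $\pi$.
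\end{proof}

Combining Theorems~\ref{thm:monotonic} and~\ref{thm:1d} with Theorem~\ref{thm:main}, we can transfer ergodicity from one system to another.

\begin{corollary}
Let $\pi$ be the invariant measure of an exponentially ergodic positive-rate PCA that is one-dimensional or monotonic. Then every positive-rate PCA or IPS that preserves $\pi$ is exponentially ergodic.
\end{corollary}

The Bernoulli case of~\cite{MT26} corresponds to the PCA that ignores its input.

\section{Spatial mixing method: invariant Gibbs measures}
\label{sec:mixing}

In this section we relate the LSI to the decay of spatial correlations. We call a measure $\pi$ with full support \emph{weakly mixing} if
\begin{equation}\label{eq:wm}
 \norm{\pi(\cdot\mid[w])-\pi}_A\leq C\abs{A}e^{-c\dist(A,B)}
\end{equation}
for all finite $A,B$ and all $w\in S^B$. This is the terminology of spin systems, not that of ergodic theory.

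\subsection{A necessary condition}

For reversible Glauber dynamics the next statement is classical (see~\cite{MO94}).

\begin{proposition}\label{prop:necessary}
If a positive-rate system is exponentially ergodic and its invariant measure $\pi$ has finite energy, then $\pi$ is weakly mixing.
\end{proposition}
\begin{proof}
Let $L=\dist(A,B)$, which we may assume to be large, and let $(X^t)$ be a stationary trajectory. For a PCA, take $t=\lfloor(L-1)/(2r)\rfloor$. Then $X^t_A$ and $X^t_B$ are independent given $X^0$, so the left side of~\eqref{eq:wm} is at most $d_A(t)$.

For an IPS, call a ring \emph{inner} if its site is within distance $L/2$ of $A$, and \emph{outer} otherwise. Let $Y^{\mathrm{in}}$ and $Y^{\mathrm{out}}$ be the configurations obtained at time $t$ from $X^0$ by performing only the inner or only the outer updates. A \emph{chain} is a sequence of $n=\lfloor L/(8r)\rfloor$ rings at increasing times in $[0,t]$, all within distance $L$ of $A$, with consecutive sites at most $2r$ apart. Let $E$ be the event that a chain exists, and $E'$ the event that a chain of outer rings exists. Tracing disagreements backwards, we see that $X^t_A=Y^{\mathrm{in}}_A$ off $E$ and that $X^t_B=Y^{\mathrm{out}}_B$ off $E'$.

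Finite energy gives $\pi K_j\leq C\pi$. Summing over the sites of a chain and integrating over its times, we get
\begin{align*}
 \PP(E,\,X^t_B=w)&\leq\sum_{j_1,\ldots,j_n}\int_{0<s_1<\cdots<s_n<t}\pi\Phi^{s_1}K_{j_1}\Phi^{s_2-s_1}\cdots K_{j_n}\Phi^{t-s_n}([w])\,\mathrm{d}s\\
 &\leq\delta\,\pi([w]),\qquad\text{where }\delta=\abs{A}(2L+1)^d\,\frac{(Ct)^n}{n!}.
\end{align*}
In particular $\PP(E)\leq\delta$. Taking $t$ to be a small multiple of $L$ makes $\delta\leq C\abs{A}e^{-cL}$.

The event $\{X^t_B=w\}\setminus E'$ is determined by $X^0$ and the outer updates. Given these, the law of $Y^{\mathrm{in}}_A$ is within $\delta+d_A(t)$ of $\pi_A$. The left side of~\eqref{eq:wm} is therefore at most $3\delta+d_A(t)$.
\end{proof}

\subsection{A recursion over boxes}

We use the bisection scheme of Cesi~\cite{Ces01} and of Dai Pra, Paganoni and Posta~\cite{DPP02}. A \emph{cut} of a box $R$ with longest side $L$ is a slab of width $\lfloor\sqrt L\rfloor$, perpendicular to a longest side and lying in its middle third. It separates the rest of $R$ into two boxes $A$ and $B$.

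\begin{lemma}\label{lem:recursion}
Let $\eta$ be a non-increasing function tending to $0$, and let $\nu$ be a distribution on $S^{\Lambda_n}$ that has finite energy with constant $\varepsilon$. Suppose that for every cut of a box $R\subseteq\Lambda_n$ with longest side $L\geq L_0$, and given any pattern on $\Lambda_n\setminus R$, the conditional law of $(x_A,x_B)$ satisfies
\begin{equation}\label{eq:cross}
 \nu(a,b)\,\nu(a',b')\leq(1+\eta(L))\,\nu(a,b')\,\nu(a',b)
\end{equation}
for all $a,a',b,b'$. Then the logarithmic Sobolev constant of $\nu$ is at most $n^{o(1)}$. It is bounded in $n$ if $\sum_j\eta(2^jL_0)<\infty$. These bounds depend only on $d$, $\abs{S}$, $\varepsilon$, $L_0$ and $\eta$.
\end{lemma}
\begin{proof}
Let $\mu$ have density $f$ with respect to $\nu$, and take all relative entropies with respect to~$\nu$. First condition both measures on a pattern outside $R$. Summing~\eqref{eq:cross} gives $\abs{\nu(a,b)-\nu(a)\nu(b)}\leq\eta\,\nu(a)\nu(b)$, where $\eta=\eta(L)$. For the conditioned measures, the inequalities of Jensen and Pinsker yield
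\begin{align*}
 D_A+D_B-D_{A\cup B}&\leq\log\nu(f_Af_B)\leq\sum_{a,b}(f_A(a)-1)(f_B(b)-1)\big(\nu(a,b)-\nu(a)\nu(b)\big)\\
 &\leq\eta\,\nu(\abs{f_A-1})\,\nu(\abs{f_B-1})\leq2\eta D_R.
\end{align*}
Thus $D_A+D_B\leq(1+2\eta)D_R$. Now average over the pattern with respect to $\mu$. In terms of $\Delta(R)=D_{\Lambda_n}(\mu)-D_{\Lambda_n\setminus R}(\mu)$, the result reads
\begin{equation}\label{eq:twoblock}
 (1-2\eta)\,\Delta(R)\leq\Delta(R\setminus A)+\Delta(R\setminus B).
\end{equation}

Let $g(L)$ be the least constant such that $\Delta(R)\leq g(L)\sum_{k\in R}\Dir_k(\sqrt f)$ for all $f$ and all boxes $R$ with sides at most $L$. For large $L$, a box with longest side $L$ has at least $\sqrt L/4$ disjoint cuts. The boxes $R\setminus A$ and $R\setminus B$ overlap only in the cut, and their sides in the direction that was cut are at most $2L/3$. We average~\eqref{eq:twoblock} over the disjoint cuts, and repeat this in at most $d$ directions. For large $L$, we obtain
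\[
 g(L)\leq\big(1+C\eta(2L/3)+CL^{-1/2}\big)\,g(2L/3).
\]
To start the recursion, note that conditionally on the pattern outside $R$,
\[
 \Ent f\leq\frac{\Var f}{\nu(f)}\leq\frac{4(\max f)(\osc_R\sqrt f)^2}{\varepsilon^{\abs{R}}\max f}.
\]
By Lemma~\ref{lem:osc}, $g(L)$ is thus bounded for each fixed $L$. Since $\Delta(\Lambda_n)=\Ent f$, both claims follow by iterating the recursion.
\end{proof}

\subsection{One and two dimensions}

For a measure $\pi$ on $S^\ZZ$ with full support, let $\psi(\ell)$ be the supremum of $\big\lvert\frac{\pi(E\cap F)}{\pi(E)\pi(F)}-1\big\rvert$ over all $k$ and all cylinders $E$ and $F$ based in $(-\infty,k]$ and $(k+\ell,\infty)$ respectively. The measure is \emph{$\psi$-mixing} if $\psi(\ell)\to0$.

\begin{theorem}\label{thm:psi}
A positive-rate system on $\ZZ$ that preserves a $\psi$-mixing measure with finite energy is uniformly ergodic. It is exponentially ergodic if $\sum_j\psi(2^j)<\infty$. In particular, every positive-rate PCA or IPS on $\ZZ$ that preserves a Gibbs measure is exponentially ergodic.
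\end{theorem}
\begin{proof}
Let $\nu=\pi_{\Lambda_n}$. Each of the four probabilities in~\eqref{eq:cross} is proportional to the probability of the intersection of two cylinders, one on each side of the cut. Hence~\eqref{eq:cross} holds for large $L$ with $1+\eta(L)=(1+\psi)^2/(1-\psi)^2$, where $\psi=\psi(\lfloor\sqrt L\rfloor)$. The first two claims follow from Lemma~\ref{lem:recursion} and Theorem~\ref{thm:main}. A Gibbs measure on $\ZZ$ is a Markov chain of finite order with positive transition probabilities, so its coefficient $\psi(\ell)$ decays exponentially.
\end{proof}

\begin{theorem}\label{thm:2d}
For a positive-rate system on $\ZZ^2$ that preserves a Gibbs measure $\pi$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] the system is exponentially ergodic;
\item[\rm(ii)] $\pi$ is weakly mixing;
\item[\rm(iii)] $\pi$ satisfies the LSI.
\end{enumerate}
\end{theorem}
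\begin{proof}
Proposition~\ref{prop:necessary} gives (i)$\Rightarrow$(ii), and Theorem~\ref{thm:main} gives (iii)$\Rightarrow$(i). The implication (ii)$\Rightarrow$(iii) is essentially the theorem of Martinelli, Olivieri and Schonmann~\cite{MOS94}. We include a proof because~\eqref{eq:wm} is formally weaker than their hypothesis.

We may assume that the interaction has range $r$. Let $\pi_V^\tau$ be the Gibbs distribution in a finite set $V$ with boundary condition $\tau$, and let $\varepsilon$ be a finite energy constant for all these distributions. By~\eqref{eq:wm},
\begin{equation}\label{eq:wmgibbs}
 \norm{\pi_V^\tau-\pi_V^{\tau'}}_I\leq C\abs{I}e^{-c\dist(I,V^c)}\qquad(I\subseteq V).
\end{equation}
In particular $\pi_{\Lambda_n}^\tau\to\pi$. By Lemma~\ref{lem:recursion}, it suffices to verify~\eqref{eq:cross} for $\nu=\pi^\tau_{\Lambda_n}$, with $\eta(L)=1/L$ and $L$ large.

Let $V$ be a cut of $R$, say vertical, with $A$ on its left and $B$ on its right. A \emph{column} is a union of $r$ consecutive vertical lines of $V$. Put $w=\lceil(\log L)^2\rceil$ and $w'=\lceil(\log w)^2\rceil$. Consider two boundary conditions for $V$ that differ only on $B$, and let $I$ be the column at distance $w$ from $B$. We couple the two distributions on $I$ in three steps.
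\begin{itemize}
\item Let $I_1$ consist of the sites of $I$ at distance at least $w$ from $V^c$. Since $\abs{I_1}\leq rL$, by~\eqref{eq:wmgibbs} we can achieve agreement on $I_1$ with probability at least $\frac12$.
\item Let $I_2$ consist of the sites of $I\setminus I_1$ at distance at least $w'$ from $V^c\cup I_1$. Since $\abs{I_2}\leq2rw$, by~\eqref{eq:wmgibbs} for $V\setminus I_1$ we can then achieve agreement on $I_2$ with probability at least $\frac12$.
\item At most $4rw'$ sites of $I$ remain. They can be made to agree with probability at least $\varepsilon^{4rw'}$.
\end{itemize}
So the patterns on $I$ agree with probability at least $p=\frac14\varepsilon^{4rw'}=L^{-o(1)}$. If they do, the conditional distributions to the left of $I$ coincide. If not, we repeat the procedure in the part of $V$ to the left of $I$. There is room for at least $\sqrt L/(2(w+r))$ attempts. The two distributions on the leftmost column of $V$ are therefore within total variation distance $\delta=\exp(-L^{1/4})$.

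The conditional probability $\nu(a,b)$ is the product of a function of $a$, a function of $b$, and the partition function $Z(a,b)$ of $V$. Suppose that $a$ and $a'$ differ at a single site. Then $Z(a',b)/Z(a,b)$ is the expectation, under the Gibbs distribution in $V$, of a function of the leftmost column. This function does not depend on $b$ and takes values in $[1/C,C]$. Replacing $b$ by $b'$ thus changes the ratio by a factor of at most $1+C\delta$. As $Z$ depends on at most $rL$ sites of $A$, we get~\eqref{eq:cross} with the factor $(1+C\delta)^{rL}\leq1+1/L$.
\end{proof}

\subsection{Higher dimensions and the Ising model}

In any dimension, a Gibbs measure that satisfies the Dobrushin--Shlosman complete analyticity condition satisfies the LSI~\cite{SZ92}. Theorem~\ref{thm:main}(a) therefore applies to every interaction at sufficiently high temperature. For the Ising model, Theorem~\ref{thm:monotonic} allows us to treat the whole phase diagram.

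\begin{theorem}\label{thm:ising}
Let $\pi$ be a Gibbs measure of the nearest-neighbour ferromagnetic Ising model on $\ZZ^d$, $d\geq2$, with inverse temperature $\beta>0$ and external field $h$. A positive-rate PCA or IPS that preserves $\pi$ is exponentially ergodic if and only if $h\neq0$ or $\beta<\beta_c$.
\end{theorem}
\begin{proof}
Suppose that $h=0$ and $\beta\geq\beta_c$. Weak mixing would imply that the Gibbs measure is unique and has exponentially decaying correlations. Uniqueness fails for $\beta>\beta_c$, and the susceptibility is infinite at $\beta_c$~\cite{Sim80}. Proposition~\ref{prop:necessary} thus rules out exponential ergodicity.

Suppose now that $h\neq0$ or $\beta<\beta_c$. We use two known results.
\begin{itemize}
\item In this region, the difference between the expectations of $x_0$ under the Gibbs distributions in a ball with $+$ and with $-$ boundary condition decays exponentially in the radius (see~\cite{Ott20} and the references there).
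\item A monotonic positive-rate PCA is exponentially ergodic if the same decay holds for the stationary distributions of its restrictions to balls with maximal and with minimal boundary condition~\cite[Thm.~1]{Lou04}.
\end{itemize}
Let $\Psi$ be the PCA that redraws every spin from its Gibbs conditional distribution given its $2d$ neighbours. It is monotonic and has positive rates. The lattice is bipartite, so the product $\nu$ of the marginals of $\pi$ on the even and on the odd sites is invariant under $\Psi$. The same holds in a ball with fixed boundary condition. By the two results above, $\Psi$ is exponentially ergodic. By Theorem~\ref{thm:monotonic}, $\nu$ satisfies the LSI.

Take a sample from $\nu$, keep its even spins, and redraw the odd ones by a standard update of $\Psi$. The result $X$ has law $\pi$. Changing the sample or the update variable at site $k$ affects $X$ only in $k+\Lambda_1$. The LSI for $\nu$, the subadditivity of entropy and~\eqref{eq:product} now give
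\[
 \Ent(u^2)\leq C\sum_k\pi\big((\osc_{k+\Lambda_1}u)^2\big).
\]
By Lemma~\ref{lem:osc}, $\pi$ satisfies the LSI, and Theorem~\ref{thm:main}(a) applies.
\end{proof}

\section{Open problems}
\label{sec:open}

The converse of Theorem~\ref{thm:main}(a) has been proved here for one-dimensional PCA, for monotonic PCA, and for two-dimensional systems with an invariant Gibbs measure.

\begin{openproblem}
Does the invariant measure of every exponentially ergodic positive-rate system satisfy the LSI?
\end{openproblem}

Weak mixing of an invariant Gibbs measure is necessary for exponential ergodicity in all dimensions. Our proof that it is sufficient uses the geometry of the plane.

\begin{openproblem}
For $d\geq3$, is every positive-rate system that preserves a weakly mixing Gibbs measure ergodic?
\end{openproblem}

Finally, Theorem~\ref{thm:ising} excludes exponential convergence at the critical point, but says nothing about slower convergence. The following is a case of~\cite[Question~1]{MT26} that our methods do not reach.

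\begin{openproblem}
Is every positive-rate system that preserves the critical Ising measure on $\ZZ^2$ ergodic?
\end{openproblem}

\end{document}
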